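\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Multipoint Seshadri constants on elliptic ruled surfaces.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defin}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{rem}[teo]{Remark}
\newcommand{\PP}{{\bf P}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\OO}{\mathcal O}
\newcommand{\e}{\mathfrak e}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hspace{\fill}$\rule{2mm}{2mm}$\medskip}

\begin{document}
\maketitle

\begin{abstract}
We compute the Seshadri constant of every ample divisor at $r$ very general points of the elliptic ruled surface with invariant $e=-1$, and of the very general one with $e=0$, for all $r\geq 2$ other than $3,5,7,9$. The base may be any complex elliptic curve outside an explicit countable set. In contrast with the case of one point, at most three types of exceptional curves are needed, and the volume bound is attained on a whole interval of polarizations.
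\end{abstract}

\section{Introduction.}

Demailly's Seshadri constant \cite{De} of an ample divisor $A$ on a surface has a version $\epsilon(A;r)$ for $r$ very general points. It is at most $\sqrt{A^2/r}$, and deciding when equality holds is a problem of Nagata type.

For one point, Fuentes Garc\'{\i}a \cite{Fu} solved this problem on every elliptic ruled surface. His main theorem concerns the surface $S_{-1}$ with invariant $e=-1$. At a very general point its Seshadri constants are computed by an infinite sequence of exceptional curves. They are always rational, and they reach the upper bound only on countably many rays of the ample cone.

Less is known for several points. Hanumanthu and Mukhopadhyay \cite{HM} treat $r\leq e$ points on ruled surfaces with $e>0$, and Dionne and Roth \cite{DR} treat part of the ample cone of $\PP^1\times\PP^1$. Irrational values on rational surfaces were found by Laface and Ugaglia \cite{LU}. Recently OpenAI proved Nagata's conjecture \cite{O1} and showed that $\epsilon(A;r)=\sqrt{A^2/r}$ when $r$ is large in terms of $A$ \cite{O2}. By \cite{Br} and \cite{It} it is enough that $r\geq (dA)^2$, where $|dA|$ contains an integral nodal curve. For a fixed $r$, this covers only finitely many rays on $S_{-1}$.

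In this paper we fix $r$ and let $A$ be arbitrary. On an elliptic ruled surface with fibre $f$, put $Z=-\frac12K_S\equiv X_0+\frac e2f$. If $e\leq0$, a divisor $A\equiv aZ+bf$ is ample exactly when $a,b>0$. We have $A^2=2ab$, and we set
$$
m(A)=\frac1a\sqrt{\frac{A^2}{r}}=\sqrt{\frac{2b}{ra}}.
$$
In the next two theorems, $X$ is a complex elliptic curve whose $j$-invariant is not integral over $\ZZ[\frac12]$. For instance, $j$ may be any transcendental number, or $\frac13$.

\begin{teo}\label{main1}
Let $r\geq2$, $r\neq3,5,7,9$. Let $A\equiv aZ+bf$ be an ample divisor on the surface $S_{-1}$ over $X$, and let $m=m(A)$.
\begin{enumerate}
\item If $m\leq\frac1{2r}$, then $\epsilon(A;r)=4b$.
\item If $r$ is odd and $\frac1{2r}\leq m\leq1$, or $r$ is even and $\frac1{2r}\leq m\leq1-\frac1{2r}$, then
$$\epsilon(A;r)=\sqrt{A^2/r}.$$
\item If $r$ is even and $1-\frac1{2r}\leq m\leq1$, then
$$\epsilon(A;r)=\frac{(2r-1)a+4b}{4r-1}.$$
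\item If $m\geq1$, then $\epsilon(A;r)=a$.
\end{enumerate}
\end{teo}

\begin{teo}\label{main2}
Let $r\geq2$, $r\neq3,5,7,9$. Let $S_\e=\PP(\OO_X\oplus\OO_X(\e))$, with $\e\in Pic^0(X)$ outside a countable set. Let $A\equiv aZ+bf$ be an ample divisor on $S_\e$.
\begin{enumerate}
\item If $r$ is even, then $\epsilon(A;r)=\min\{a,\sqrt{A^2/r}\}$.
\item If $r$ is odd, then $\epsilon(A;r)=\min\left\{a,\ \frac{(2r-1)a+4b}{4r-1},\ \sqrt{A^2/r}\right\}$.
\end{enumerate}
\end{teo}

Thus the rationality found in \cite{Fu} already fails for two points: the section $X_0$ of $S_{-1}=Sym^2X$ has $\epsilon(X_0;2)=1/\sqrt2$.

We take from \cite{O1} the degeneration of theta functions to the monomials of a polygon (see \cite{Te}, and \cite{Br} for a tropical version). We also use Dumnicki's cutting of polygons \cite{Du}, the normal bundle of a curve in the total space of a family as in \cite{Pe}, and elementary transformations as in \cite{Fu}, \cite{DR} and \cite{LU}.

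Two further ideas are needed. First, $S_{-1}$ is rigid, so the continuous parameter that produces irrational values has to come from the points. We divide them into two equal groups, which cuts the space of theta functions into two triangles of variable shape. This settles every even $r$. Second, for odd $r$ we share a single point between two components of a degeneration, in an arbitrary proportion.

We expect the same formulas for $r=3,5,7,9$ and for every elliptic curve, but we do not prove this. Remark \ref{final} lists what we obtain in those cases.

\section{Preliminaries on Seshadri constants.}

Let $S$ be a smooth complex projective surface. Blow up $r$ distinct points, and let $E=E_1+\dots+E_r$ be the exceptional divisor. We use the same letter for a divisor and its pull-back. For very general points,
$$
\epsilon(A;r)=\sup\{t\,|\,A-tE\hbox{ is nef}\}.
$$
A class which is nef on one fibre of a smooth projective family over an irreducible base is nef on the very general fibre (\cite{La}, 1.4.14).

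\begin{defin}
A weighted point of a smooth surface consists of a point, a smooth curve $\tau=0$ through it, and a weight $0<\alpha\leq1$. Complete $\tau$ to local coordinates $(\tau,\zeta)$. A function has multiplicity at least $M$ at the weighted point if all its monomials $\tau^i\zeta^h$ satisfy $i\geq\alpha(M-h)$.

Given $M$, a finite set $\Sigma$ of weighted points kills a finite dimensional space $V$ of sections of a line bundle if no nonzero element of $V$ has multiplicity at least $M$ at all points of $\Sigma$.
\end{defin}

Since $\alpha\leq1$, this does not depend on $\zeta$. For $\alpha=1$ it is the usual multiplicity, and points have weight $1$ unless we say otherwise. Killing $V$ means that some minor does not vanish, so it is an open condition on $\Sigma$.

\begin{lemma}\label{reduction}
Let $A$ be an ample $\QQ$-divisor with $A^2=r$ and $\epsilon(A;r)<1$. Then there are integers $M>d>0$, with $dA$ integral, such that no set of $r$ points kills $H^0(dA)$. The pair $(d,M)$ can be replaced by any multiple.
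\end{lemma}
\pf Choose the points so that all the numbers $h^0(dA-ME)$ are minimal. The class $D=A-E$ has $D^2=0$, and $D\cdot C<0$ for some curve $C$. For small $t>0$, the class $D-tC$ has positive square and meets $A$ positively, so it is big. Hence $D$ is big, and so is $D-tE$ for small rational $t>0$. A multiple $dA-ME$ of this divisor is effective. By minimality the same holds for every choice of the points. For the last claim, take powers of sections. \qed

From now on $M>d$, and $d$ is as large and divisible as needed. The rest of this section holds over any algebraically closed field $\Bbbk$. The next lemma collects two standard degenerations (compare \cite{Du} and \cite{It}).

\begin{lemma}\label{limits}
\begin{enumerate}
\item Let $\Bbbk^*$ act on the surface, and let $V=\bigoplus V_i$ with $s(tx)=t^is(x)$ for $s\in V_i$. If $\Sigma_1$ kills $V_{\leq c}$ and $\Sigma_2$ kills $V_{\geq c}$, then $t\Sigma_1\cup t^{-1}\Sigma_2$ kills $V$ for general $t$.
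\item Fix local coordinates at a point and a monomial order. If $r$ points kill the span of the least monomials of the elements of $V$, then $r$ points kill $V$.
\end{enumerate}
\end{lemma}
\pf 1. Otherwise there is a nonzero $\sum s_i$, with $s_i\in V_i\otimes\Bbbk((t))$, having multiplicity at least $M$ on that set. Let $s'$ and $s''$ be the terms of lowest order in $t$ of $\sum t^is_i$ and $\sum t^{-i}s_i$. They have multiplicity at least $M$ on $\Sigma_1$ and $\Sigma_2$ respectively. Comparing orders, every index occurring in $s'$ is at most every index occurring in $s''$. So $s'\in V_{\leq c}$ or $s''\in V_{\geq c}$, a contradiction.

2. Take a basis of $V$ with distinct least monomials, and positive integral weights on the coordinates which select these monomials. Rescale the coordinates by the corresponding powers of $t$. After normalization the basis tends to those monomials as $t\to0$, and a minor which is nonzero in the limit is nonzero. \qed

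The monomial $y^jz^n$ has exponent $(j,n)$. The {\it height} of a polygon is the length of its projection to the $n$-axis. A convex polygon is a {\it kite of size $\rho$} if it has height $\rho$ and area $\rho/2$, and contains a horizontal segment of length $1$. For a triangle the last condition is automatic.

\begin{lemma}\label{kite}
Let $\Pi$ be a kite of size $\rho$. Let $\Sigma$ be a set of weighted points of total weight $\rho$ on the line $y=1$ of the torus, with curves transversal to that line. Then $\Sigma$ kills the Laurent polynomials with exponents in any translate of $d\Pi$.
\end{lemma}
\pf The length of the horizontal slices of $\Pi$ is a concave function on an interval of length $\rho$. It reaches $1$ and has integral $\rho/2$, so its graph bounds a triangle of height $1$.

Write a nonzero polynomial as $F=(y-1)^hG$ with $G(1,z)\neq0$. The coefficient of $z^n$ in $F$ is divisible by $(y-1)^h$, so it vanishes unless the slice at level $n$ has length at least $h$. Hence $h\leq d$, and these levels lie in an interval of length $\rho(d-h)$. So $G(1,z)$ has at most $\rho(d-h)$ nonzero roots.

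On the other hand, take $\zeta=y-1$ at a point of weight $\alpha$. Multiplicity $M$ there gives a root of $G(1,z)$ of order at least $\alpha(M-h)$. The total $\rho(M-h)$ is too large. \qed

A rational polygon $\Pi$ of area $k/2$, with $k$ an integer, is {\it full} if $k$ general points kill the Laurent polynomials with exponents in $d\Pi$ whenever $M>d$ and $d\Pi$ is a lattice polygon. Kites of integral size are full. By Lemma \ref{limits}, a polygon which is cut by a line into two full polygons is full.

\begin{lemma}\label{two}
A rational triangle of height $2$ and area $k/2$, with $k\geq2$, is full.
\end{lemma}
\pf The longest horizontal slice has length $k/2$. With $F=(y-1)^hG$ as above, the order $i$ of $G(1,z)$ at $z=1$ therefore satisfies $i\leq2(d-2h/k)$. By Lemma \ref{limits} it suffices to kill the polynomials in $Y,\zeta$ of weighted degree at most $d$, where $\deg Y=2/k$ and $\deg\zeta=1/2$.

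Take $k$ points on the parabola $Y=\zeta^2$, whose equation has weighted degree $1$. Write a polynomial as $(\zeta^2-Y)^gH$ with $H$ nonzero on the parabola. The restriction of $H$ has degree at most $k(d-g)$ in $\zeta$, so it cannot have $k$ roots of order $M-g$. \qed

We quote one more result. It is the two dimensional case of Proposition 8.1 of \cite{It}, which follows the method of \cite{O2} and holds in every characteristic. It says that the corresponding polarized toric surface has maximal $k$-point Seshadri constant.

\begin{teo}\label{triangle}
The triangle with vertices $(0,0),(u,0),(0,u')$ is full if $u\geq2$ and $u'\geq3$ are rational and $k=uu'$ is an integer.
\end{teo}

In particular it is full when $u,u'\geq2$ and $k\geq9$.

\section{Preliminaries on ruled surfaces.}

Let $S$ be a ruled surface over a complex elliptic curve $X$ (see \cite{Ha}, V.2). The class $Z=-\frac12K_{S/X}$ satisfies $Z^2=0$ and $Z\cdot f=1$, and it is nef when $e\leq0$. On the blow-up of $S$ at $r$ very general points, define
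$$
D_m=Z+\frac r2m^2f-mE,\qquad \Lambda(S)=\{m\in[0,1]\,|\,D_m\hbox{ is nef}\}.
$$
We have $D_m^2=0$, and $\Lambda(S)$ is closed. For $A\equiv aZ+bf$ ample, $A-\sqrt{A^2/r}\,E\equiv aD_{m(A)}$. In particular, for $e\leq0$ and rational $m\in(0,1]$,
\begin{equation}\label{normal}
m\in\Lambda(S)\iff\epsilon(aZ+bf;r)=1,\quad\hbox{where } a=\frac1m,\ b=\frac{rm}2 .
\end{equation}
Here $2ab=r$, so Lemma \ref{reduction} applies.

Contracting the strict transforms of the fibres through the $r$ points gives the elementary transform $S'$. Its invariant has the parity of $e+r$. Comparing relative canonical classes,
\begin{equation}\label{elm}
E_i'=f-E_i,\qquad Z'=Z+\frac r2f-E.
\end{equation}
These two formulas hold over a base curve of any genus.

\begin{lemma}\label{symmetry}
Put $\Lambda^-=\Lambda(S_{-1})$ and $\Lambda^+=\bigcup_\e\Lambda(S_\e)$, where $\e$ runs over $Pic^0(X)$.
\begin{enumerate}
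\item $\Lambda(S_\e)=\Lambda^+$ for all $\e$ outside a countable set.
\item The map $m\mapsto1-m$ preserves $\Lambda^+$ and $\Lambda^-$ if $r$ is even, and exchanges them if $r$ is odd.
\end{enumerate}
\end{lemma}
\pf Each element of $\Lambda^+$ lies in $\Lambda(S_\e)$ for very general $\e$. Applying this to a countable dense subset gives 1.

Any two bundles of rank two on $X$ with the same determinant belong to an irreducible family. The general one is stable in odd degree, and is a sum of two line bundles of equal degree in even degree (see \cite{At}). So $\Lambda(S)\subset\Lambda^-$ for every $S$ with $e$ odd, and $\Lambda(S)\subset\Lambda^+$ for every $S$ with $e$ even. Now 2 follows, because (\ref{elm}) gives $D'_{1-m}=D_m$. \qed

We will use the following model of $S_{-1}$. Let the $2$-torsion group $G$ of $X$ act on $X$ by translations, and faithfully on $\PP^1$ by the maps $\sigma\mapsto\pm\sigma^{\pm1}$. The quotient $(X\times\PP^1)/G$ is ruled over $X/G\cong X$. A section of nonpositive square would come from a fixed point of $G$ on $\PP^1$, and there is none. So the quotient is $S_{-1}$.

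The curves $X\times\{\sigma\}$ push forward to divisors of class $4Z$, and these cover $S_{-1}$. The image of $\sigma=0$ is a smooth curve $T\equiv2Z$. Let $\eta\in G$ be the element acting by $\sigma\mapsto-\sigma$; it can be any nonzero element of $G$. Then $T=X/\eta$, and its normal bundle $(X\times{\bf A}^1)/\eta$ has order two.

\begin{lemma}\label{curves}
If $e$ is odd, the numerical class $B=4Z-E_1$ is effective. If $e+r$ is odd, the numerical class $B'=4Z+(2r-1)f-4E+E_1$ is effective. Moreover,
$$
D_m\cdot B=m(2rm-1),\qquad D_m\cdot B'=(1-m)(2r(1-m)-1).
$$
\end{lemma}
\pf For $e=-1$ we have just seen the first claim. For $e\geq1$ use $4Z\equiv4X_0+2ef$. The second claim is the first one on $S'$, since $B'=4Z'-E_1'$. \qed

The next lemma passes from $m$ to a multiple of $m$.

\begin{lemma}\label{cone}
Let $\mathcal S\to\Delta$ be a family of ruled surfaces over $X$ with $e\leq0$, parametrized by a smooth irreducible curve. Let $C\equiv\ell Z$ be a smooth irreducible curve in the fibre over $0\in\Delta$. Let $R\to C$ be the exceptional divisor of the blow-up of $\mathcal S$ along $C$. If $m>0$ is rational and $\ell m\in\Lambda(R)$, then $m\in\Lambda(\mathcal S_t)$ for some $t$.
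\end{lemma}
\pf Suppose not, and take $a,b$ as in (\ref{normal}). Represent $aZ+bf$ by a $\QQ$-divisor on $\mathcal S$. Some pair $(d,M)$ satisfies Lemma \ref{reduction} for infinitely many $t$. By semicontinuity it does so on all fibres, including the generic one.

Choose $r$ very general points of $R$, and formal sections of the blown-up family through them. Over $\CC((t))$ there is a divisor of class $d(aZ+bf)$ with multiplicity at least $M$ at these sections. Let $h$ be the multiplicity along $C$ of its closure in $\mathcal S$ over $\CC[[t]]$. The special fibre of the closure contains $hC$, so $h\ell\leq da$.

The normal bundle of $C$ in $\mathcal S$ has degree zero. Hence the strict transform cuts on $R$ a divisor of class $hZ+d\ell bf$, with multiplicity at least $M$ at the chosen points. By hypothesis $\frac a\ell Z+\ell bf-E$ is nef on the blow-up of $R$. But
$$
\left(\tfrac a\ell Z+\ell bf-E\right)\cdot(hZ+d\ell bf-ME)=dab+h\ell b-rM\leq r(d-M)<0.
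$$
\qed

For a line bundle $N$ of degree zero on an elliptic curve, let $S(N)$ be the decomposable ruled surface obtained by adding a section at infinity to $N$. For the constant family and $C=T$, the surface $R$ is $R_\eta=(X\times\PP^1)/\eta$, which is $S(N)$ for the normal bundle $N$ of $T$. So for rational $m>0$,
\begin{equation}\label{half}
2m\in\Lambda(R_\eta)\ \Longrightarrow\ m\in\Lambda^-.
\end{equation}

\section{Nef divisors of square zero.}

\subsection{The middle range.}

In this subsection $X$ is any complex elliptic curve. The discriminant argument below is a weighted form of the Hurwitz bound of \cite{Fu}.

\begin{prop}\label{middle}
Let $r\geq9$, and let $S$ be an elliptic ruled surface with $e\leq0$ which is not a product. Then $[\frac2r,\frac12]\subset\Lambda(S)$.
\end{prop}
\pf Let $m$ be rational in this interval. Take $a,b$ as in (\ref{normal}) and put $\lambda=2b/a$. Fix a local coordinate $z$ at a point of the base.

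The sections with self-intersection $c\geq0$ form a family of dimension at most $c$. For $c>0$ this is because their normal bundle has $h^0=c$. For $c=0$ they are disjoint, so there are at most two of them. The jets of local sections modulo $z^{c+1}$ depend on $c+1$ parameters. So we can choose a local affine coordinate $y$ on the fibres such that, for all $c<\lambda$, no section of square $c$ agrees with $y=0$ modulo $z^{c+1}$.

Let $v$ be the monomial valuation with $v(z)=1$ and $v(y)=\lambda$. We claim that every irreducible curve $C\equiv kZ+\beta f$ satisfies
$$
v(C)\leq\beta+\tfrac12k\lambda .
$$
This is clear for a fibre. For a section, $C^2=2\beta\geq0$, and $v(C)\leq\min\{\lambda,2\beta\}$ by the choice of $y$.

For $k\geq2$, let $\sum_{j=0}^kF_j(z)y^j$ be an equation of $C$, so that $F_j$ has order at least $v(C)-\lambda j$. Its discriminant is a nonzero section of a line bundle of degree $(2k-2)\beta$ on the base. It is homogeneous of degree $2k-2$ and isobaric of weight $k(k-1)$ in the $F_j$. So $(2k-2)v(C)-k(k-1)\lambda\leq(2k-2)\beta$, which proves the claim.

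By additivity $v\leq2bd$ on the nonzero sections of $d(aZ+bf)$. For a monomial order refining $v$, their least monomials lie in $d$ times the right triangle with legs $a\geq2$ and $2b\geq2$. This triangle is full by Theorem \ref{triangle}. We conclude by Lemmas \ref{limits} and \ref{reduction}. \qed

\begin{cor}\label{bulk}
If $r\geq9$, then $[0,\frac12]\subset\Lambda^+$ and $[\frac1r,\frac12]\subset\Lambda^-$.
\end{cor}
\pf Applied to $S_{-1}$ and to $R_\eta$, the proposition and (\ref{half}) show that $\Lambda^-$ contains $[\frac2r,\frac12]$ and $[\frac1r,\frac14]$. These intervals overlap.

For rational $m\in(0,\frac12]$, choose an integer $\ell$ with $\frac14\leq\ell m\leq\frac12$. If $\ell=1$ the proposition gives $m\in\Lambda^+$. Otherwise consider the family of the surfaces $S(N)$ over $Pic^0(X)$, at a point $N_0$ of exact order $\ell$. A trivialization of $N_0^\ell$ defines a smooth irreducible curve $C=\{y^\ell=1\}\equiv\ell Z$. Its normal bundle in the total space is an extension of $\OO_C$ by $\OO_C$.

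If this extension were split, $C$ would extend to the first order deformation of $N_0$. The norm of the tautological section $y$ on the extended curve would then trivialize the $\ell$-th power of that deformation. This is impossible, because multiplication by $\ell$ on $Pic^0(X)$ is \'etale. So the surface $R$ of Lemma \ref{cone} has $e=0$ and is not a product. Hence $\ell m\in\Lambda(R)$ and $m\in\Lambda^+$. \qed

\subsection{Theta functions and tilings.}

From now on $j(X)$ is not integral over $\ZZ[\frac12]$. Then there are an odd prime $p$ and a field isomorphism of $\CC$ with $K=\CC_p$ under which $|j(X)|>1$. Our problem is algebraic, so we may work over $K$. Let $\Bbbk$ be the residue field. The curve $X$ is now a Tate curve $K^*/q^{\ZZ}$ (see \cite{FP}).

Consider any Tate curve, and normalize the valuation $v:K^*\to\QQ$ by $v(q)=1$. A line bundle $N$ of degree zero on it is the quotient of $K\times K^*$ by $(y,z)\mapsto(u^{-1}y,qz)$, for some $u\in K^*$. We call $\nu=v(u)$ a {\it slope} of $N$. Multiplying $y$ by a power of $z$ changes $\nu$ by an arbitrary integer.

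For a line bundle $P$ of degree $db$, let
$$
V[J,J']=\bigoplus_{J\leq j\leq J'}H^0(P\otimes N^{-j}),
$$
regarded as a space of sections on the total space of $N$. The sections of a divisor of class $d(aZ+bf)$ on $S(N)$ form such a space $V[0,da]$. The elements of $V[J,J']$ are the everywhere convergent series $s=\sum c_{j,n}y^jz^n$, with $J\leq j\leq J'$ and $n\in\ZZ$, which satisfy
\begin{equation}\label{theta}
s(u^{-1}y,qz)=\gamma z^{-db}s(y,z).
\end{equation}
Here $\gamma\in K^*$ depends on $P$.

The {\it reduction} of $s\neq0$ is obtained by dividing by a coefficient of least valuation and passing to $\Bbbk$. It is a nonzero Laurent polynomial. If $s$ has multiplicity at least $M$ at a point with unit coordinates, so has its reduction at the reduced point.

A {\it tiling} is a sequence $g_0\leq g_1\leq\dots\leq g_l=g_0+b$ of rational affine functions on an interval $[0,c]$. Its tiles are
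$$
\Pi_i=\{(j,n)\,|\,0\leq j\leq c,\ g_{i-1}(j)\leq n\leq g_i(j)\}.
$$

\begin{prop}\label{tiles}
Suppose that $\nu$ lies strictly between the least and the greatest slope of the $g_i$. Then there are points $(y_i,z_i)\in(K^*)^2$, for $1\leq i\leq l$, with the following property. For every nonzero $s\in V[0,dc]$ there is an $i$ such that the reduction of $s(y_iy,z_iz)$ has its exponents in a translate of $d\Pi_i$. These points do not depend on $P$, and the $v(z_i)$ are distinct modulo $\ZZ$.
\end{prop}
\pf Let $\nu_i$ be the slope of $g_i$. Write $\nu=\sum_{i=1}^l\lambda_i\nu_i$, with positive rational $\lambda_i$ of sum $1$. Extend $\nu_i$ and $\lambda_i$ periodically, and put $g_{i+l}=g_i+b$. Define linear forms in $(j,n)$ by
$$
\varphi_i=n-\nu_ij,\qquad\xi_0=0,\qquad\xi_{i+1}=\xi_i-\lambda_i\varphi_i.
$$
Then $\xi_i=\xi_{i+l}+(n-\nu j)$. Choose $(y_i,z_i)$ with $v(y_i^jz_i^n)=\xi_i(j,n)$. The values $v(z_i)$ decrease strictly, by a total of $1$ over a period.

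Given $s$, let $\Phi_i=\min_{j,n}\big(v(c_{j,n})+\xi_i(j,n)\big)$, and define $h_i$ by $\Phi_i-\Phi_{i+1}=\lambda_ih_i$. An exponent of the $i$-th reduction attains the minimum $\Phi_i$. Testing it in the minima $\Phi_{i+1}$ and $\Phi_{i-1}$ gives
$$
\varphi_i(j,n)\leq h_i,\qquad\varphi_{i-1}(j,n)\geq h_{i-1}.
$$
By (\ref{theta}), $\Phi_i=\Phi_{i+l}+v(\gamma)-db\,\xi_{i+l}(0,1)$. Taking differences, $h_{i+l}=h_i+db$. So the sequence $t_i=h_i-dg_i(0)$ is periodic, and $t_i\leq t_{i-1}$ for some $1\leq i\leq l$. For this $i$ the exponents lie in $d\Pi_i+(0,t_{i-1})$. \qed

Suppose that all the tiles are kites. For each $i$, lift to $K$ a set given by Lemma \ref{kite}, and multiply it by $(y_i,z_i)$. By the proposition, the union of these sets kills $V[0,dc]$, for every $P$ of degree $db$.

Our main tiling is the following one. Let $\rho\geq b$ and $c=\rho/b$, and put
\begin{equation}\label{pair}
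g_0=bj,\qquad g_1=b+\Big(b-\frac{b^2}\rho\Big)j,\qquad g_2=b+bj.
\end{equation}
Its tiles are the triangles with vertices $(0,0),(0,b),(c,\rho)$ and $(0,b),(c,\rho),(c,\rho+b)$. Both are kites of size $\rho$. The proposition applies whenever $b-b^2/\rho<\nu<b$. This is an open condition, so $b$ can vary while $N$ stays fixed. Note that $b-b^2/\rho\leq\rho/4$.

\subsection{An even number of points.}

\begin{prop}\label{stack}
Let $r=2(k_1+\dots+k_l)$ with $k_i$ positive integers. Let $m>0$ be rational and $b=rm/2$. Suppose that $N$ has slope $\nu$, and that $b\leq k_i$ and $b-b^2/k_i<\nu<b$ for all $i$. Then $m\in\Lambda(S(N))$.
\end{prop}
\pf By Lemma \ref{reduction} it is enough to kill $V[0,da]$ with $r$ points, where $a=r/2b$. Put $J_i=d(k_1+\dots+k_i)/b$, so $J_0=0$ and $J_l=da$. Off the zero section, $V[J_{i-1},J_i]$ is the space $V[0,dk_i/b]$ of the bundle $P\otimes N^{-J_{i-1}}$. By the tiling (\ref{pair}) with $\rho=k_i$, it is killed by $2k_i$ points. Now apply Lemma \ref{limits} repeatedly to the scaling action on $N$. \qed

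\begin{cor}\label{even}
If $r$ is even, then $\Lambda^+=[0,1]$ and $[\frac1{2r},\frac12]\subset\Lambda^-$.
\end{cor}
\pf For rational $m\in(0,1)$, take $k_1=r/2$ and any $N$ whose slope lies in the required interval. This gives the first claim.

For the second, let $m\in(\frac1{2r},\frac12)$ be rational, with $b=rm$ not an integer. By (\ref{half}) it suffices to verify the hypotheses of the proposition for this $b$ on some $R_\eta$.

Suppose $b<1$, and take $\eta=-1$. The functions $z'=z^2$ and $y=\sigma/z$ are invariant under $\eta$, and the period $q$ acts by $(y,z')\mapsto(q^{-1}y,q^2z')$. So $\nu=\frac12$ is a slope. We take all $k_i=1$; then $b-b^2\leq\frac14<\nu<b$.

Suppose $b>1$, and take $\eta=\sqrt q$. It acts by $(\sigma,z)\mapsto(-\sigma,\sqrt q\,z)$, so every integer is a slope. Take $\nu=\lfloor b\rfloor$. Since $r/2\geq\nu+1$, we can write $r/2$ as a sum of integers $k_i$ with $\nu+1\leq k_i\leq2\nu+1$. Then $b<k_i$ and $b-b^2/k_i\leq k_i/4<\nu<b$. \qed

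\subsection{An odd number of points.}

For odd $r$, Corollary \ref{bulk} leaves open the interval $[\frac1{2r},\frac1r]$ on $S_{-1}$. We study it on the double cover $X\times\PP^1$ of $R_{-1}$. A set is {\it symmetric} if it is invariant under the covering involution $\iota(z,\sigma)=(-z,-\sigma)$.

Fix a rational number $w=1+\delta$ with $0<\delta<1$, and a line bundle $P$ of degree $dw$ on $X$. Weighted points of $X\times{\bf A}^1$ will refer to the curves on which $\sigma$ is constant. A set of total weight $\rho$ is {\it good} if it kills the polynomials of degree at most $d\rho/2w$ in $H^0(P)[\sigma]$. We assume that these bounds are integers for the finitely many $\rho$ used below.

\begin{lemma}\label{glue}
Let $\Sigma$ and $\Sigma'$ be good sets. Suppose that they contain points of rational weights $\alpha$ and $1-\alpha$ respectively, lying over the same point $x\in X$. Then there is a good set consisting of one point of weight $1$ over $x$ and of the other points of $\Sigma$ and $\Sigma'$, with new $\sigma$-coordinates.

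If $\Sigma$ is symmetric and $\iota\Sigma'$ is also good, we can attach both $\Sigma'$ and $\iota\Sigma'$ in this way and obtain a symmetric good set.
\end{lemma}
\pf By openness we may suppose that in each set the $\sigma$-coordinates are distinct. Let the two points be $(x,\sigma_0)\in\Sigma$ and, after a translation, $(x,0)\in\Sigma'$. Let $J$ and $J'$ be the degree bounds of $\Sigma$ and $\Sigma'$, and put $\tau=\sigma-\sigma_0$.

We work over the Puiseux series in a new variable $t$. Keep the other points of $\Sigma$. Place the point of weight $1$ over $x$ at $\tau=t^{1-\alpha}$. Place each other point $(x',\sigma')$ of $\Sigma'$ over $x'$ at $\tau=t/\sigma'$. It suffices to show that this set is good. Suppose that $s\neq0$ has degree at most $J+J'$ and multiplicity at least $M$ on it.

Expand $s=\sum\zeta^hs_h(\tau)$, where $\zeta$ is a local coordinate at $x$. Give $t$ order $1$ and $\tau$ order $\theta\in[0,1]$. Let $O_h(\theta)$ be the order of $s_h$, so that $O=\min_hO_h$ is the order of $s$. Put $\kappa=O(1)-O(0)$ and $\mu_h=\max\{M-h,0\}$. Since $(\tau-t^{1-\alpha})^{\mu_h}$ divides $s_h$, the slope of the concave function $O_h$ drops by at least $\mu_h$ at $\theta=1-\alpha$. Therefore
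$$
O_h'(1^-)+(1-\alpha)\mu_h\ \leq\ O_h(1)-O_h(0)\ \leq\ O_h'(0^+)-\alpha\mu_h .
$$

Let $s^0(\tau)$ and $s^1(U)$, with $U=\tau/t$, be the initial forms of $s$ at $\theta=0$ and $\theta=1$. They inherit the multiplicities at the other points of $\Sigma$ and of $\Sigma'$ respectively.

If $\zeta^h$ occurs in $s^1$, then $O_h(1)-O_h(0)\leq\kappa$. So its coefficient has degree $O_h'(1^-)\leq\kappa-(1-\alpha)\mu_h$ in $U$. If $\kappa\leq J'$, the polynomial $\sigma^{J'}s^1(1/\sigma)$ would contradict the goodness of $\Sigma'$. Hence $\kappa>J'$.

If $\zeta^h$ occurs in $s^0$, then $O_h(1)-O_h(0)\geq\kappa$. So its coefficient vanishes at $\tau=0$ to order $O_h'(0^+)\geq J'+\alpha\mu_h$. Then $s^0/\tau^{J'}$ contradicts the goodness of $\Sigma$.

For the last claim, add the images under $\iota$ of the new points, with the same $t$. Now $s$ has degree at most $J+2J'$. The argument applies at both places, and we divide $s^0$ by $(\sigma^2-\sigma_0^2)^{J'}$. \qed

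\begin{lemma}\label{tail}
Let $\delta\leq\frac13$ and $x\in X$. There is a good set consisting of five points of weight $1$ and one point of weight $1-2\delta$ over $x$.
\end{lemma}
\pf We use the trivial bundle with slope $\nu=1$, so that $\sigma=yz$, and we take $b=w$. The curves on which $yz$ is constant are transversal to $y=1$, also over $\Bbbk$. So weighted multiplicities pass to the reduction, and Lemma \ref{kite} applies to them.

First take the tiling (\ref{pair}) with $\rho=2-2\delta$. We have $\rho\geq w$ and $w-w^2/\rho<1<w$. In each tile use two points, of weights $1$ and $1-2\delta$. This gives a good set with weights $1,1,1-2\delta,1-2\delta$.

Next take $c=1$ and the tiling
$$
g_0=\delta j,\qquad g_1=\delta+\delta j,\qquad g_2=\delta+wj,\qquad g_3=w+\delta j.
$$
Its slopes satisfy $\delta<1<w$. The first tile is a kite of size $2\delta$, with horizontal diagonal at $n=\delta$. The other two are kites of size $1$ after exchanging the coordinates. This gives a good set with weights $1,1,2\delta$.

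Both sets are good for every $P$, so they stay good when translated along $X$. Move the first so that one of its points of weight $1-2\delta$ lies over $x$. Then attach a translate of the second at its other point of that weight, by Lemma \ref{glue}. \qed

In the next lemma a point of weight $0$ imposes no condition. Its essential feature is that $k$ may have either parity.

\begin{lemma}\label{centre}
There is a symmetric good set with $2k$ points of weight $1$ and two points of weight $\alpha$ in each of the following cases:
\begin{enumerate}
\item $\alpha=0$, $k\geq9$ and $k\delta\geq2w$.
\item $\alpha=2\delta<1$, $k\geq4$ and $(k-2)\delta\leq2w$.
\end{enumerate}
\end{lemma}
\pf Put $a=(k+\alpha)/w$, so that the degree bound is $da$. For $s=\sum c_{j,n}\sigma^jz^n$, equation (\ref{theta}) reads $q^nc_{j,n}=\gamma c_{j,n+dw}$. So a coefficient of least valuation has $v(\gamma)\leq n\leq v(\gamma)+dw$. Up to a power of $z$, the reduction of $s$ is therefore a form of bidegree $(dw,da)$ in $(z,\sigma)$. It suffices to kill these forms by a symmetric set in $\PP^1\times\PP^1$ over $\Bbbk$. Indeed, by openness such a set can be moved into the torus, and then lifted symmetrically to $K$.

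Make the elementary transformation of $\PP^1\times\PP^1$, ruled over the $\sigma$-line, at a general symmetric pair. Since $p$ is odd, the two points have different $z$-coordinates, so the result is again $\PP^1\times\PP^1$. The induced involution is nontrivial on the fibre $\sigma=0$, so in a suitable coordinate it is again $\iota$. Start with a general symmetric set $\Sigma'$ with the given weights, and do this at its $k$ pairs of weight $1$. We obtain a symmetric set $\Sigma$ whose elementary transform is $\Sigma'$.

Suppose that a nonzero form $F$ has multiplicity at least $M$ on $\Sigma$. We have $M\geq d+1$, and $da\geq2k$ because $d$ is large. Replacing $F$ by $F^d$ and $d$ by $d(d+1)$, we may suppose instead that $F$ has bidegree $(dw,da-2k)$ and multiplicity at least $d$. Transform $F$ by (\ref{elm}), and add the $2k$ fibres through the points of weight $1$. We get a form $F'$ of bidegree $(dw,da')$, where
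$$
a'=a+k(w-2)=\alpha+\beta,\qquad\beta=\frac{k\delta^2-\alpha\delta}w.
$$
It has multiplicity greater than $d\delta$ at the points of $\Sigma'$ of weight $1$, and at least $d$ at the two points of weight $\alpha$.

Choose coordinates $Y$ on the fibres and $W$ on the base so that these two points are $(0,0)$ and $(\infty,\infty)$, and $\iota(Y,W)=(Y^{-1},W^{-1})$. The exponents $(j,n)$ of the monomials $Y^jW^n$ of $F'$ lie in $dH$, where $H$ is given by
$$
0\leq j\leq w,\qquad0\leq n\leq a',\qquad\alpha(1-j)\leq n\leq a'-\alpha(j-\delta).
$$
The polygon $H$ is centrally symmetric. Its diagonal from $(0,\alpha)$ to $(w,\beta)$ cuts it into
$$
Q=conv\{(0,\alpha),(1,0),(w,0),(w,\beta)\}
$$
and the image of $Q$ under the symmetry. The polygon $Q/\delta$ has area $k/2$, and we claim that it is full.

In case 1 it is a right triangle with legs $w/\delta>2$ and $k\delta/w\geq2$, so Theorem \ref{triangle} applies.

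In case 2, cut $Q$ along the segment from $(0,2\delta)$ to $(w,0)$. The lower triangle has base $\delta$ and height $2\delta$, so it is $\delta$ times a kite of size $2$. The upper one has area $(k-2)\delta^2/2$, and its height is $2\delta$ because $\beta=(k-2)\delta^2/w\leq2\delta$. So Lemma \ref{two} applies to it, and the claim follows.

Let $\Sigma_1$ be a set of $k$ points which kills the polynomials with exponents in $dQ$, for the multiplicity $d\delta+1$. Then $\iota\Sigma_1$ does the same for the other half of $dH$. Apply Lemma \ref{limits} to the one-parameter subgroup normal to the diagonal. The set $t\Sigma_1\cup t^{-1}\iota\Sigma_1$ is symmetric and kills the polynomials with exponents in $dH$. Hence so does a general symmetric set of $2k$ points. This contradicts the existence of $F'$. \qed

\begin{prop}\label{odd}
If $r\geq10$, then $[\frac1{2r},\frac1r]\subset\Lambda^-$.
\end{prop}
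\pf By (\ref{half}) it suffices to show that $w/r\in\Lambda(R_{-1})$ for every rational $w\in(1,2)$. Suppose not, and pull back to $X\times\PP^1$ the sections given by Lemma \ref{reduction}. They have degree $dw$ on $X$ and degree $dr/w$ in $\sigma$. So, for suitable $d,M,P$, no symmetric set of $2r$ points is good.

If $r\delta\geq2w$, this contradicts case 1 of Lemma \ref{centre} with $k=r$.

Otherwise $\delta<2/(r-2)\leq\frac14$, and case 2 applies with $k=r-6$. It gives a symmetric good set with a point of weight $2\delta$ over some $x\in X$. Consider the sets $\Sigma'$ of the type of Lemma \ref{tail} over $x$. They form an irreducible family. By that lemma, the goodness of $\Sigma'$ and the goodness of $\iota\Sigma'$ are nonempty open conditions on it, so both hold for some $\Sigma'$. Lemma \ref{glue} now gives a symmetric good set of $2(k+1+5)=2r$ points of weight $1$, a contradiction. \qed

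\section{Seshadri constants on elliptic ruled surfaces.}

We can now determine all the nef classes $D_m$.

\begin{teo}\label{sets}
Suppose that $j(X)$ is not integral over $\ZZ[\frac12]$.
\begin{enumerate}
\item If $r\geq2$ is even, then
$$\Lambda^+=[0,1],\qquad\Lambda^-=\{0\}\cup\left[\tfrac1{2r},1-\tfrac1{2r}\right]\cup\{1\}.$$
\item If $r\geq11$ is odd, then
$$\Lambda^+=\left[0,1-\tfrac1{2r}\right]\cup\{1\},\qquad\Lambda^-=\{0\}\cup\left[\tfrac1{2r},1\right].$$
\end{enumerate}
\end{teo}
\pf In both cases $[0,\frac12]\subset\Lambda^+$ and $[\frac1{2r},\frac12]\subset\Lambda^-$. For even $r$ this is Corollary \ref{even}. For odd $r$ it follows from Corollary \ref{bulk} and Proposition \ref{odd}. Also $0\in\Lambda^-$ because $Z$ is nef, while the class $B$ of Lemma \ref{curves} excludes $(0,\frac1{2r})$ from $\Lambda^-$. This determines both sets on $[0,\frac12]$, and Lemma \ref{symmetry} gives the other half. \qed

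\noindent{\bf Proof of Theorems \ref{main1} and \ref{main2}:} Let $S$ be $S_{-1}$, or a surface $S_\e$ with $\Lambda(S_\e)=\Lambda^+$. Put $m=m(A)$. If $m\in\Lambda(S)$, then $\epsilon(A;r)=\sqrt{A^2/r}$.

If $m\geq1$, then $A-aE\equiv aD_1+(b-\frac r2a)f$ is nef and orthogonal to $f-E_1$. So $\epsilon(A;r)=a$.

Otherwise $m$ lies in a gap $(m_1,m_2)$ of $\Lambda(S)$. A convex combination of $aD_{m_1}$ and $aD_{m_2}$ has the form $A-tE$, and this class is nef. If the gap is $(0,\frac1{2r})$, the class is orthogonal to the effective class $B$. If the gap is $(1-\frac1{2r},1)$, then $e+r$ is odd and the class is orthogonal to the effective class $B'$. In either case $t$ is maximal, and it equals respectively
$$
\frac{A\cdot B}{E\cdot B}=4b\qquad\hbox{or}\qquad\frac{A\cdot B'}{E\cdot B'}=\frac{(2r-1)a+4b}{4r-1}.
$$
The formulas agree at the endpoints of the intervals, so Theorem \ref{main1} follows. In Theorem \ref{main2}, each term of the minimum is an upper bound, and we have shown that one of them is attained. \qed

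\begin{rem}\label{final}
{\rm The prime $p$ had to be odd only in Lemma \ref{centre}. So for even $r$ both theorems hold whenever $j(X)$ is not an algebraic integer, and their proof does not use Theorem \ref{triangle}.

For an arbitrary elliptic curve and any $r\geq9$, Corollary \ref{bulk} and Lemma \ref{symmetry} still give $\epsilon(A;r)=\sqrt{A^2/r}$ on $S_{-1}$ when $\frac1r\leq m(A)\leq1-\frac1r$, and on the very general $S_\e$ when $m(A)\leq1-\frac1r$.

The complete answer for $r=3,5,7,9$ remains open. For comparison, the theorem of \cite{Fu} for $r=1$ gives $\Lambda^-=\{1\}\cup\{\frac n{n+1}\,|\,n\geq0\}$.}
\end{rem}

\begin{thebibliography}{99}

\bibitem{At} M. F. Atiyah, {\it Vector bundles over an elliptic curve}, Proc. London Math. Soc. 7 (1957), 414--452.

\bibitem{Br} J. Bruce, {\it A tropical viewpoint on the Nagata--Biran--Szemberg conjecture}, arXiv:2610.41931.

\bibitem{De} J.-P. Demailly, {\it Singular Hermitian metrics on positive line bundles}, Lecture Notes in Math. 1507, Springer, 1992, 87--104.

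\bibitem{DR} C. Dionne, M. Roth, {\it Seshadri constants on $\PP^1\times\PP^1$ and applications to the symplectic packing problem}, Forum Math. Sigma 13 (2025), e191.

\bibitem{Du} M. Dumnicki, {\it Cutting diagram method for systems of plane curves with base points}, Ann. Polon. Math. 90 (2007), 131--143.

\bibitem{FP} J. Fresnel, M. van der Put, {\it Rigid analytic geometry and its applications}, Birkh\"auser, 2004.

\bibitem{Fu} L. Fuentes Garc\'{\i}a, {\it Seshadri constants on ruled surfaces: the rational and the elliptic cases}, arXiv:math/0503253.

\bibitem{HM} K. Hanumanthu, A. Mukhopadhyay, {\it Multi-point Seshadri constants on ruled surfaces}, arXiv:1610.07812.

\bibitem{Ha} R. Hartshorne, {\it Algebraic geometry}, Springer, 1977.

\bibitem{It} A. Ito, {\it Nagata's conjecture and multipoint Seshadri constants via Newton--Okounkov bodies}, arXiv:2612.12634.

\bibitem{LU} A. Laface, L. Ugaglia, {\it Irrational Seshadri constants from dihedral orbits}, arXiv:2609.26521.

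\bibitem{La} R. Lazarsfeld, {\it Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{O1} OpenAI, {\it Nagata's conjecture for plane curves}, preprint, 2026, github.com/openai/math.

\bibitem{O2} OpenAI, {\it Maximal Seshadri constants on arbitrary polarized surfaces}, preprint, 2026, github.com/openai/math.

\bibitem{Pe} I. Petrakiev, {\it Homogeneous interpolation and some continued fractions}, Trans. Amer. Math. Soc. Ser. B 1 (2014), 23--44.

\bibitem{Te} J. Tevelev, {\it On OpenAI's proof of the Nagata conjecture}, arXiv:2610.30050.

\end{thebibliography}

\end{document}
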